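# Uniform Hilbert–Schmidt stability: a sharp dichotomy, and higher-rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akhtiamov and Dogon proved that a finitely generated residually finite group is uniformly Hilbert–Schmidt stable if and only if it is virtually abelian. We remove finite generation and prove a sharp dichotomy for all countable groups: the modulus of stability is either $O(\varepsilon)$ or always at least $\sqrt2$. We then show that for irreducible higher-rank lattices without Hermitian factors, a small change of dimension is the only source of instability. This settles, for these lattices, a problem left open by Glebsky, Lubotzky, Monod and Rangarajan. For Hermitian factors we identify the exact obstruction.

## 1. Introduction

Let $\Gamma$ be a countable group, and put $\|T\|_2=(\frac1n\operatorname{Tr}T^*T)^{1/2}$ on $M_n(\mathbb C)$. The *defect* of $\varphi:\Gamma\to U(n)$ is $\sup_{g,h}\|\varphi(g)\varphi(h)-\varphi(gh)\|_2$. Put
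$$\delta_\Gamma(\varepsilon)=\sup_{n,\varphi}\ \inf_{\rho\in\operatorname{Hom}(\Gamma,U(n))}\ \sup_{\gamma}\|\varphi(\gamma)-\rho(\gamma)\|_2,$$
where $\varphi$ ranges over maps of defect at most $\varepsilon$.

The group is *uniformly HS-stable* if $\delta_\Gamma(\varepsilon)\to0$ as $\varepsilon\to0$. It is *flexibly stable* if the same holds when $\rho$ may be replaced by $W^*\rho W$, where $\rho$ has dimension $m=(1+o(1))n$ and $W:\mathbb C^n\to\mathbb C^m$ is an isometry. *Ulam stability* is the analogue of uniform HS-stability for the operator norm.

### Previous results

* Akhtiamov and Dogon [AD] proved that a finitely generated residually finite group is uniformly HS-stable if and only if it is virtually abelian. Their proof gives $\delta_\Gamma\ge\frac12$ in the unstable case, and $\delta_\Gamma(\varepsilon)=O(\varepsilon)$ for every countable virtually abelian group. They also proved that an amenable group is uniformly HS-stable if and only if its finite-dimensional irreducible unitary representations have bounded dimension. They asked whether this extends to sofic groups.
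* Amenable groups are flexibly stable, with error $O(\varepsilon)$ and $m\le(1+O(\varepsilon^2))n$. This is due to De Chiffre, Ozawa and Thom [DOT], after Gowers and Hatami for finite groups.
* For $r\ge3$, the group $SL_r(\mathbb Z)$ is Ulam stable [BOT] and uniformly flexibly stable in permutations [BC], as are its analogues over rings of integers. These proofs use bounded generation by elementary matrices.
* Glebsky, Lubotzky, Monod and Rangarajan [GLMR] proved uniform stability in submultiplicative norms for lattices in groups with their property $G(\mathcal Q_1,\mathcal Q_2)$. This property excludes $SL_3(\mathbb R)$ and all groups with a rank-one factor. The norm $\|\cdot\|_2$ is not submultiplicative. They note that higher-rank lattices are not uniformly HS-stable by [AD], and leave flexible stability open.

### New results

Let $N(\Gamma)$ be the intersection of the kernels of all finite-dimensional unitary representations of $\Gamma$. It is trivial when $\Gamma$ is residually finite.

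**Theorem A.** *For every countable group $\Gamma$ the following are equivalent.*

1. *$\Gamma$ is uniformly HS-stable.*
2. *$\delta_\Gamma(\varepsilon)=O(\varepsilon)$.*
3. *$\delta_\Gamma(\varepsilon_0)<\sqrt2$ for some $\varepsilon_0>0$.*
4. *$\Gamma/N(\Gamma)$ is virtually abelian and $\Gamma$ is flexibly stable.*

*If $N(\Gamma)$ is amenable, they hold if and only if $\Gamma/N(\Gamma)$ is virtually abelian. In particular, a residually finite group, finitely generated or not, either is virtually abelian or has $\delta_\Gamma(\varepsilon)\ge\sqrt2$ for all $\varepsilon>0$. The constant $\sqrt2$ is optimal, even among residually finite groups.*

Our second theorem supplies the flexible stability in (4) for a large class of nonamenable groups. Let $G=G_1\times\dots\times G_k$, where each factor is of one of the following types.

* **Real:** a connected noncompact simple Lie group with finite centre. It is *Hermitian* if its fundamental group is infinite.
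* **Non-archimedean:** the group of rational points of a simply connected, absolutely almost simple, isotropic group over a non-archimedean local field.
* **Tree:** a Burger–Mozes universal group $U(F)^+$ acting on a regular tree, where $F$ is a finite 2-transitive group of degree at least 3 [BM1]. Its rank is 1.

Throughout, the sum of the split ranks is at least 2. A lattice $\Gamma<G$ is *irreducible* if every $G_i$ acts ergodically on $G/\Gamma$, or equivalently if every $G_i\Gamma$ is dense. We do not assume cocompactness.

Let $H^2(G,\mathbb T)$ denote Borel cohomology. Let $D(\Gamma)$ be the subgroup of classes $[\omega]$ such that $\omega|_\Gamma$ is the multiplier of a nonzero finite-dimensional projective unitary representation of $\Gamma$.

**Theorem B.** *Let $\Gamma<G$ be an irreducible lattice. Suppose that $G$ has no Hermitian factor, or that $D(\Gamma)$ is finite. There is a constant $C$, depending only on $G$ in the first case, such that the following hold for all $n$ and all $\varepsilon>0$.*

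*(i) If $\varphi:\Gamma\to U(n)$ has defect at most $\varepsilon$, there are a representation $\rho:\Gamma\to U(m)$ and an isometry $W:\mathbb C^n\to\mathbb C^m$ with*
$$n\le m\le(1+C\varepsilon^2)n,\qquad \sup_\gamma\|\varphi(\gamma)-W^*\rho(\gamma)W\|_2\le C\varepsilon .$$

*(ii) If $\varphi:\Gamma\to U(n)$ has operator-norm defect at most $\varepsilon$, it is uniformly within $C\varepsilon$, in operator norm, of a representation in $U(n)$.*

*(iii) If $\varphi:\Gamma\to\operatorname{Sym}(n)$ has normalized Hamming defect at most $\varepsilon$, there is an action of $\Gamma$ on $m\in[n,(1+C\varepsilon)n]$ points in which each $\gamma$ agrees with $\varphi(\gamma)$ at all but $C\varepsilon n$ points.*

**Theorem C.** *If $G$ has no tree factor and $D(\Gamma)$ is infinite, then $\Gamma$ is neither flexibly stable nor Ulam stable. Thus, for irreducible lattices in such $G$, each of these two properties is equivalent to finiteness of $D(\Gamma)$.*

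Part (ii) goes beyond [GLMR] for, among others, cocompact lattices in $SL_3(\mathbb R)$ and in $SL_2(\mathbb C)^2$. We do not decide whether $D(\Gamma)$ is always finite in the Hermitian case.

**Corollary D.** *A lattice as in Theorem B is uniformly HS-stable if and only if $\Gamma/N(\Gamma)$ is virtually abelian. In particular, the finitely presented torsion-free simple groups of Burger and Mozes are uniformly HS-stable.*

The first assertion combines Theorems A and B. The simple groups in question are lattices with dense projections in products $U(\mathrm{Alt}(2a))^+\times U(\mathrm{Alt}(2b))^+$ [BM2, §6]. They satisfy $N(\Gamma)=\Gamma$ by Malcev's theorem.

**Method.** We induce $\varphi$ to $G$ and correct it on finitely many amenable subgroups, using the dilation method of [DOT]. Higher rank forces the corrections to generate a central extension of $G$. No iteration is needed, so submultiplicativity plays no role.

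Induction and Mautner's lemma also underlie [GLMR]. Our centrality argument follows Steinberg's [St], and Damjanović and Katok used such central extensions in cocycle rigidity.

We regard all finite-dimensional spaces as subspaces of $\ell^2$ and extend operators by zero. When comparing with a map into $U(n)$, we keep the normalization $1/n$ and write $e_0$ for the projection onto $\mathbb C^n$.

## 2. Proof of Theorem A

Write $N=N(\Gamma)$. Clearly (2)⇒(1)⇒(3).

**Step 1: (3) implies that $\Gamma/N$ is virtually abelian.** We sharpen the corner argument of [DOT, AD]. Let $\pi$ be an irreducible representation on $\mathbb C^{n+1}$, and let $\varphi(\gamma)\in U(n)$ be a unitary polar factor of $e_0\pi(\gamma)e_0$. At least $n-1$ singular values of this corner equal 1. Hence $\|\varphi(\gamma)-\pi(\gamma)\|_2\le3/\sqrt n$, and $\varphi$ has defect at most $9/\sqrt n$.

Let $\rho:\Gamma\to U(n)$ be a representation, and average over the compact closure of $(\rho,\pi)(\Gamma)$. The mean of $\rho\pi^*$ intertwines $\pi$ with $\rho$, so it vanishes by Schur's lemma. The mean of $\|\rho-\pi\|_2^2$ is therefore $(2n+1)/n>2$. It follows that
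$$\delta_\Gamma(9/\sqrt n)\ge\sqrt2-3/\sqrt n .$$

So (3) bounds the dimensions of the irreducible representations of the Bohr compactification of $\Gamma$. By Moore's theorem [M1], a locally compact group whose irreducible representations have bounded dimension has an abelian subgroup of finite index. Since $\Gamma/N$ embeds in the Bohr compactification, Step 1 follows. In particular, (1)⇒(4).

**Step 2: each of (3) and (4) implies (2).** Under either assumption, $\Gamma/N$ is virtually abelian. Moreover, there are $\varepsilon_0>0$ and $\delta_0<\sqrt2$ such that every map of defect at most $\varepsilon_0$ is within $\delta_0$ of the identity on $N$.

For $u\in U(n)$ put $R_j(u)=(u\oplus\bar u\oplus1_n\oplus1_n)^{\otimes j}$. This is a representation of $U(n)$. With the norm normalized in its own dimension, taking traces gives
$$\|R_j(u)-R_j(v)\|_2^2=2-2\left(1-\tfrac14\|u-v\|_2^2\right)^j\le\tfrac j2\|u-v\|_2^2 .$$
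Let $\varphi$ have defect at most $\varepsilon\le\varepsilon_0$, and take $j=\lceil\varepsilon_0^2/\varepsilon^2\rceil$. Then $R_j\circ\varphi$ has defect at most $\varepsilon_0$. For $\gamma\in N$ we obtain
$$\exp\left(-\tfrac j4\|\varphi(\gamma)-1\|_2^2\right)\ge1-\delta_0^2/2>0 .$$
Thus $\|\varphi(\gamma)-1\|_2=O(\varepsilon)$ uniformly on $N$.

Evaluating $\varphi$ on coset representatives gives a map on $\Gamma/N$ of defect $O(\varepsilon)$, whose pullback is $O(\varepsilon)$-close to $\varphi$. The linear estimate of [AD] for virtually abelian groups now gives (2).

If $N$ is amenable and $\Gamma/N$ is virtually abelian, then $\Gamma$ is amenable, so (4) holds by [DOT].

**Step 3: optimality.** The group $\Gamma_p=\bigoplus_{\mathbb N}PSL_2(\mathbb F_p)$, for $p$ a large prime, is amenable and residually finite, but not virtually abelian. Nontrivial normalized irreducible characters of $PSL_2(\mathbb F_p)$ have modulus at most $\eta_p=O(p^{-1/2})$ away from the identity.

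Finite-dimensional irreducible representations of $\Gamma_p$ are finite tensor products of representations of the factors. So every finite-dimensional unitary representation of $\Gamma_p$ has normalized character with real part at least $-\eta_p$. It is therefore within $\sqrt{2+2\eta_p}$ of the trivial representation. By [DOT],
$$\delta_{\Gamma_p}(\varepsilon)\le\sqrt{2+2\eta_p}+O(\varepsilon).$$
Let $p\to\infty$. ∎

**The question of [AD] on sofic groups.** Known constructions combine to give a negative answer. They also show that flexible stability cannot be omitted from (4).

Let $S$ be an infinite finitely generated simple amenable group [JM]. The free product $\Gamma=S*S$ is sofic [ES], and $N(\Gamma)=\Gamma$ by Malcev's theorem. Choose $s\in S$ with $s^2\ne1$. Following Rolli [R], let $q(\gamma)$ be the number of syllables equal to $s$ minus the number equal to $s^{-1}$, in either factor, in the normal form of $\gamma$. Then $|q(\gamma\gamma')-q(\gamma)-q(\gamma')|\le3$.

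The map $\exp(i\pi q/2j)$ has defect at most $3\pi/2j$. It takes the value $-1$ at $(s_1s_2)^j$, where $s_1,s_2$ are the two copies of $s$. Hence $\delta_\Gamma\equiv2$, although all finite-dimensional unitary representations of $\Gamma$ are trivial.

## 3. The ambient group

From now on $\Gamma<G$ is an irreducible lattice, and $X=G/\Gamma$ carries its invariant probability measure. We say that $a$ *contracts* $u$ if $a^jua^{-j}\to1$ as $j\to+\infty$.

**Lemma 1.** *Each $G_i$ has a closed abelian subgroup $A_i\ne1$ and a finite family $\mathcal U_i$ of closed subgroups normalized by $A_i$, with the following properties.*

*(a) For $U\in\mathcal U_i$, the group $A_iU$ is closed and amenable, and some element of $A_i$ contracts a dense subgroup of $U$.*

*(b) $G_i=U_1\cdots U_r$ for some $U_1,\dots,U_r\in\mathcal U_i$.*

*(c) Every element of $G_i$ is a product of a bounded number of commutators.*

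*(d) Every $a\in A_i\setminus\{1\}$ acts ergodically on $X$.*

*Proof. Real and non-archimedean factors.* In the real case, let $A_i$ be the split torus of an Iwasawa decomposition. Otherwise, fix a maximal split torus and let $A_i$ consist of the values of its cocharacters at a fixed uniformizer. Let $\mathcal U_i$ consist of the unipotent radicals of the minimal parabolic subgroups containing the torus. Then (a) holds.

We recall the standard root structure [BT]. Let $\mathcal N$ be the normalizer of the torus. For a nondivisible root $\beta$, let $U_\beta$ be the root group belonging to $\beta$ and $2\beta$. The group $\mathcal N$ normalizes $A_i$ and permutes the $U_\beta$ through the Weyl group. Each $U\in\mathcal U_i$ is generated by the root groups of a positive system, and $\mathcal N\cap U=1$. If $\alpha$ is simple for that system, then $U=U'U_\alpha$, where $U'$ is generated by the other positive root groups. Finally:

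> **(R)** For $u\in U_{-\alpha}\setminus\{1\}$ there are $u',u''\in U_\alpha$ such that $u'uu''$ lies in $\mathcal N$ and induces the reflection $s_\alpha$.

The root groups generate $G_i$; in the non-archimedean case this is the Kneser–Tits property over local fields. By Baire's theorem, every compact set lies in a finite product of root groups. By (R), for $a\in A_i$ the element $s_\alpha(a)a^{-1}=[u'uu'',a]$ is a product of six root elements. The product over simple $\alpha$ of the subgroups formed by these elements is cocompact in $A_i$. The Cartan decomposition gives (b).

If $a$ contracts $U$ and $u\in U$, then $z=\prod_{j\ge0}a^jua^{-j}$ converges, because the contraction is exponential. We have $u=[z,a]$, so (c) follows from (b).

*Tree factors.* By [BM1], $G_i$ is the type-preserving subgroup of $U(F)$. It is 2-transitive on ends, and its vertex stabilizers are transitive on spheres. It also has Tits' independence property: an element fixing an edge is a product of two elements, each fixing pointwise one of the two half-trees at that edge.

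Take $a$ of translation length 2, with fixed ends $\xi_\pm$. Let $U_\xi$ be the group of elements fixing some ray to $\xi$ pointwise. Set $A_i=\langle a\rangle$ and $\mathcal U_i=\{U_{\xi_+},U_{\xi_-}\}$.

The group $A_iU_{\xi_\pm}$ is the stabilizer of $\xi_\pm$, so it is closed and amenable. By independence, the elements fixing a half-tree containing $\xi_\pm$ are dense in $U_{\xi_\pm}$. They are contracted by one of $a,a^{-1}$. This proves (a).

The group $U_{\xi_+}$ is transitive on the ends other than $\xi_+$. So every $U_\xi$ lies in $U_{\xi_+}U_{\xi_-}U_{\xi_+}$. Every $g\in G_i$ is a product of two vertex-fixing elements: for a vertex $v$, use the stabilizer of the midpoint of $[v,gv]$. A vertex-fixing element is a bounded product of edge-fixing elements, since $F$ is generated by its point stabilizers. Thus $g$ is a bounded product of elements fixing half-trees, which gives (b).

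If $u$ fixes a half-tree, choose a hyperbolic $t$ with axis in that half-tree. The elements $t^jut^{-j}$ have disjoint supports, and $u=[\prod_{j\ge0}t^jut^{-j},t]$. This gives (c).

In all cases, (d) follows from irreducibility and the Howe–Moore property [HM, BM2]: matrix coefficients of unitary representations of $G_i$ without invariant vectors vanish at infinity. ∎

We use twice the fact that a continuous surjection between $\sigma$-compact metrizable spaces has a Borel section.

The factors $G_i$ are perfect, so their preimages in any central extension of $G$ commute. Hence $H^2(G,\mathbb T)=\prod_iH^2(G_i,\mathbb T)$. For a real factor, $H^2(G_i,\mathbb T)=\operatorname{Hom}(\pi_1G_i,\mathbb T)$. For a non-archimedean factor it is finite [PR].

**Lemma 2.** *Under the hypotheses of Theorem B, there are $c>0$ and a Borel probability measure $\nu$ on $G^2$ such that*
$$\int|\omega-1|\,d\nu\ge c$$
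*for every Borel cocycle $\omega$ representing a nontrivial element of $D(\Gamma)$. Without Hermitian factors, $c$ and $\nu$ depend only on $G$.*

*Proof.* Suppose there is no Hermitian factor. We first check that $H^2(G,\mathbb T)$ is countable.

A tree factor is an amalgam $L_1*_BL_2$ of metrizable profinite open subgroups. The groups $H^2(L_j,\mathbb T)$ and $\operatorname{Hom}_{\rm cont}(B,\mathbb T)$ are countable. If an extension splits over both $L_j$, the two splittings differ on $B$ by a character. This character determines the class, because compatible splittings glue to a continuous splitting of the amalgam. Countability follows.

Take $\nu$ equivalent to Haar measure. By [M2], $H^2(G,\mathbb T)=Z^2/B^2$, where $Z^2$ is the Polish group of almost-everywhere cocycles with the $L^1(\nu)$ topology, and $B^2$ is the analytic subgroup of coboundaries. Since $B^2$ has countable index, it is nonmeagre. It is therefore open, by Pettis' theorem. This gives $c$.

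Now suppose $D(\Gamma)$ is finite, and let $[\omega]\ne0$. The associated extension does not split even as an abstract group. Indeed, a splitting sends $g=\prod[g_j,h_j]$ to the corresponding product of commutators of arbitrary lifts. By Lemma 1(c), the $g_j,h_j$ can be chosen as Borel functions of $g$, so the splitting would be Borel.

Since $\mathbb T$ is divisible, the universal coefficient theorem gives an integral 2-cycle $\sum n_j(g_j,h_j)$ of the abstract group $G$ such that
$$\zeta=\prod\omega(g_j,h_j)^{n_j}\ne1 .$$
The number $\zeta$ depends only on $[\omega]$, and $|\zeta-1|\le\sum|n_j|\,|\omega(g_j,h_j)-1|$. Choose one cycle for each nontrivial class in $D(\Gamma)$, and let $\nu$ be uniform on the union of their supports. ∎

## 4. Bundles over $G/\Gamma$

We prove B(i) and B(ii) together. Let $\|\cdot\|$ be either $\|\cdot\|_2$ or the operator norm, and let $\varphi:\Gamma\to U(n)$ have defect at most $\varepsilon$ in this norm. We may assume that $\varepsilon$ is small; otherwise the trivial representation works after enlarging $C$.

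Let $\mathcal H=L^2(X;\ell^2)$, let $\lambda$ be the translation representation of $G$ on $\mathcal H$, and let $\mathcal M$ be the algebra of bounded decomposable operators. An operator $T$ *covers* $g$ if $T\in\mathcal M\lambda(g)$. Equivalently, $Tf=(g\cdot f)T$ for all $f\in L^\infty(X)$.

Such a $T$ is a measurable field of maps from the fibre at $x$ to the fibre at $gx$. Define $\|T\|$ as the **essential supremum** of the norms of these maps. Then
$$\|RTS\|\le\|R\|_{\rm op}\|T\|\,\|S\|_{\rm op},\qquad \|T^*\|=\|T\|=\|\,|T|\,\|,$$
and $\|\cdot\|$ is monotone on positive operators.

Write $T\approx T'$ if $\|T-T'\|\le C\varepsilon$, where $C$ depends only on $G$ and on the constant of Lemma 2. Such relations between contractions can be multiplied a bounded number of times.

A *bundle* is a projection $e\in\mathcal M$ whose fibres have constant finite rank. Let $\mathcal G(e)$ be the Polish group of pairs $(g,T)$ such that $T$ covers $g$ and $T^*T=TT^*=e$, with the strong topology on $T$. We usually omit $g$ from the notation. An *action* of a closed subgroup $P\le G$ on $e$ is a continuous homomorphism $\pi:P\to\mathcal G(e)$ such that $\pi(p)$ covers $p$.

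Let $\mathcal L$ be the Hilbert space of square-integrable fields of Hilbert–Schmidt operators on $\ell^2$. Conjugation is a continuous unitary representation of $\mathcal G(e)$ on $e\mathcal Le$.

Fix a Borel section $\sigma:X\to G$ and put $\gamma_{g,x}=\sigma(gx)^{-1}g\sigma(x)\in\Gamma$. Define
$$(\Phi(g)\xi)(gx)=\varphi(\gamma_{g,x})\xi(x).$$
Then $\Phi(g)\in\mathcal G(e_0)$ covers $g$. Since $\gamma_{gh,x}=\gamma_{g,hx}\gamma_{h,x}$, we have
$$\|\Phi(g)\Phi(h)-\Phi(gh)\|\le\varepsilon\qquad(g,h\in G).$$

**Lemma 3.** *Let $P\le G$ be closed, amenable and ergodic on $X$. There is an action $\pi$ of $P$ on a bundle $e\approx e_0$ with $\pi(p)\approx\Phi(p)$ for all $p\in P$.*

*Proof.* Let $\mathbb E$ be a left-invariant mean on $L^\infty(P)$. Give the bounded Borel functions $F:P\to e_0\mathcal H$ the form $\mathbb E_t\langle F(t),F'(t)\rangle$, and pass to the associated Hilbert space. Define
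$$(\pi_0(p)F)(t)=F(p^{-1}t),\qquad (fF)(t)=(t^{-1}\cdot f)F(t),\qquad (V\xi)(t)=\Phi(t)^*\xi .$$
Then $\pi_0$ is unitary, $\pi_0(p)f=(p\cdot f)\pi_0(p)$, and $V$ is an $L^\infty(X)$-linear isometry. Let $\mathcal K$ be the closed span of the spaces $\pi_0(p)Ve_0\mathcal H$. Each of these is a normal $L^\infty(X)$-module, and hence so is $\mathcal K$.

We check continuity. The set $Y_p=\{x:\gamma_{p,x}\ne1\}$ has measure tending to zero as $p\to1$, because $\sigma(X)$ has finite Haar measure. On the fibres over $X\setminus Y_p$, the operator $\Phi(t)\Phi(p^{-1}t)^*$ agrees with $\lambda(p)e_0$. Hence
$$\|\pi_0(p)V\xi-V\xi\|_{\mathcal K}\le2\|1_{Y_p}\xi\|_{\mathcal H}+\|\lambda(p)\xi-\xi\|_{\mathcal H}\longrightarrow0 .$$
So $\pi_0$ is continuous on $\mathcal K$, and $\mathcal K$ is separable.

Every separable normal $L^\infty(X)$-module embeds in $(1-e_0)\mathcal H$. Applying this to $\mathcal K\ominus Ve_0\mathcal H$, we may regard $\mathcal K$ as a submodule of $\mathcal H$, with $V$ the inclusion of $e_0\mathcal H$. Extended by zero, $\pi_0(p)$ covers $p$.

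Put $\Delta=\pi_0(p)e_0-\Phi(p)$ and $\Delta_t=\Phi(p^{-1}t)^*-\Phi(t)^*\Phi(p)$. Then $\|\Delta_t\|\le\varepsilon$, and
$$\Delta^*\Delta=\mathbb E_t\,\Delta_t^*\Delta_t$$
weakly in $L^\infty(X;M_n)$. Depending on the norm, the bound on $\Delta_t$ says either that $\frac1n\operatorname{Tr}(\Delta_t^*\Delta_t)\le\varepsilon^2$ almost everywhere, or that $\Delta_t^*\Delta_t\le\varepsilon^2$. Both conditions are convex and weak-* closed. Therefore $\|\Delta\|\le\varepsilon$, and consequently $\|\pi_0(p)e_0\pi_0(p)^*-e_0\|\le2\varepsilon$.

Let $Q$ be the element of least $\mathcal L$-norm in the closed convex hull of the projections $\pi_0(p)e_0\pi_0(p)^*$. By uniqueness, $Q$ commutes with $\pi_0(P)$. Passing to almost everywhere convergent subsequences shows that $0\le Q\le1$ and $\|Q-e_0\|\le2\varepsilon$.

Put $e=1_{[1/2,1]}(Q)$. Its fibres have finite rank, and the rank is constant by ergodicity. Since $|e-Q|\le2(Q-Q^2)\approx0$, we have $e\approx e_0$. Take $\pi(p)=\pi_0(p)e$. ∎

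**Lemma 4.** *Let $\pi,\pi'$ be actions of $P$ on bundles $e,e'$, with $\pi(p)\approx\pi'(p)$ for all $p$. There is an intertwining partial isometry $v\in e'\mathcal Me$ with $v\approx e$.*

*Proof.* Let $T$ be the element of least $\mathcal L$-norm in the closed convex hull of $\{\pi'(p)\pi(p)^*\}$. It is an intertwining contraction, and $T\approx e$. Let $T=v|T|$ be its polar decomposition, so that $v$ also intertwines. We have $0\le e-|T|\le e-T^*T\approx0$. Hence $v-T=v(e-|T|)\approx0$. ∎

For $y\in\mathcal G(e)$, let $\operatorname{con}(y)$ be the subgroup of $\mathcal G(e)$ contracted by $y$. Let $\mathcal C(y)$ be the commutant of $y$ in $e\mathcal Me$.

**Lemma 5.**

*(a) The projection $\operatorname{con}(y)\to G$ is injective.*

*(b) The group $\operatorname{con}(y)$ centralizes $\mathcal C(y)$.*

*(c) Suppose $y$ covers an element acting ergodically on $X$. Then $\mathcal C(y)$ is finite-dimensional. If $z$ and $u$ commute with $y$ and $u\in\operatorname{con}(z)$, then $u$ centralizes $\mathcal C(y)$.*

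*Proof.* (a) If $u\in\operatorname{con}(y)$ covers 1, then $\|y^juy^{-j}-e\|_{\mathcal L}$ is constant and tends to zero. So $u=e$.

(b) This is Mautner's lemma. Let $T\in\mathcal C(y)$ and $u_j=y^juy^{-j}\to1$. Then $\|uTu^*-T\|_{\mathcal L}=\|u_jTu_j^*-T\|_{\mathcal L}\to0$.

(c) For $S,T\in\mathcal C(y)$, the function $\operatorname{Tr}(S(x)^*T(x))$ is invariant, hence constant. An orthonormal family in $\mathcal C(y)$ is thus fibrewise orthonormal, so $\dim\mathcal C(y)\le(\operatorname{rank}e)^2$.

The elements $z$ and $u$ act unitarily on $\mathcal C(y)$. In the unitary group of this finite-dimensional space, the distance from $z^juz^{-j}$ to the identity is constant and tends to zero. So $u$ acts trivially. ∎

## 5. Proof of Theorem B

Put $A=\prod A_i$. Let $\mathcal U$ be the finite family of products $\prod V_i$ with $V_i\in\mathcal U_i$.

### Step 1. Putting the corrections on one bundle

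For each $U\in\mathcal U$, Lemma 3 gives an action $\pi_U\approx\Phi$ of $AU$ on a bundle $e_U$. Fix $U_0\in\mathcal U$. Lemma 4, applied to $A$, gives $A$-equivariant partial isometries $v_U\in e_U\mathcal Me_{U_0}$ with $v_U\approx e_0$. Set
$$e=\bigwedge_{U\in\mathcal U}v_U^*v_U .$$
This projection commutes with $\pi_{U_0}(A)$, so it is a bundle by ergodicity. For both norms, the norm of a join of projections is at most the sum of their norms. Applying this to the projections $e_{U_0}-v_U^*v_U$ gives $e\approx e_0$.

The projection $v_Uev_U^*$ commutes with $\pi_U(A)$. By Lemmas 1(a) and 5(b), it also commutes with $\pi_U(U)$. Therefore
$$\rho_U(p)=(v_Ue)^*\pi_U(p)(v_Ue)$$
is an action of $AU$ on $e$, and $\rho_U(p)\approx\Phi(p)$. All these actions agree on $A$. Write $\tilde a$ for their common value at $a\in A$.

Suppose $V\le U\cap U'$ has a dense subgroup contracted by some $b\in A$. Both lifts of that subgroup lie in $\operatorname{con}(\tilde b)$. By Lemma 5(a) and continuity, $\rho_U=\rho_{U'}$ on $V$. Thus every $V\in\mathcal U_i$, and every root group, has a well-defined lift $\tilde V\le\mathcal G(e)$ projecting isomorphically onto it.

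Let $\tilde G$ be the abstract group generated by all the $\rho_U(U)$. It is normalized by every $\tilde a$, and it maps onto $G$ by Lemma 1(b). Let $K$ be the kernel of $\tilde G\to G$.

### Step 2. The kernel $K$ is central

This is where higher rank is used.

**Case $k\ge2$.** Let $\tilde G_i$ be generated by the $\tilde V$ with $V\in\mathcal U_i$. Members of $\mathcal U_i$ and $\mathcal U_j$, for $i\ne j$, lie in a common $U\in\mathcal U$. So the groups $\tilde G_i$ commute with one another, and $K$ is the product of the groups $K\cap\tilde G_i$.

Fix $i$, and choose $j\ne i$ and $a\in A_j\setminus\{1\}$. The element $\tilde a$ commutes with $\tilde G_i$, so $K\cap\tilde G_i\subset\mathcal C(\tilde a)$. For $V\in\mathcal U_i$, a dense subgroup of $\tilde V$ is contracted by some $\tilde b$ with $b\in A_i$. By Lemma 5(c), $\tilde V$ centralizes $\mathcal C(\tilde a)$. Hence $K\cap\tilde G_i$ is central.

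**Case $k=1$.** Now $G$ is real or non-archimedean, of rank at least 2, and $\tilde G$ is generated by the $\tilde U_\beta$. We first show that
$$\tilde G\text{ centralizes }\mathcal C(\tilde a)\quad\text{for every }a\in A\setminus\{1\}.\tag{1}$$
If $a$ or $a^{-1}$ contracts $U_\beta$, apply Lemma 5(b). Otherwise $a$ centralizes $U_\beta$, and so $\tilde a$ centralizes $\tilde U_\beta$. Then apply Lemma 5(c) with $z=\tilde b$, where $b\in A$ contracts $U_\beta$. This proves (1).

Let $\tilde{\mathcal N}$ be the group of those $w\in\tilde G$ that cover an element of $\mathcal N$ and satisfy $w\tilde U_\beta w^{-1}=\tilde U_{w\beta}$ for all $\beta$.

*Claim. If $w\in\langle\tilde U_\alpha,\tilde U_{-\alpha}\rangle$ covers an element $\bar w\in\mathcal N$, then $w\in\tilde{\mathcal N}$.*

Since the rank is at least 2, some $a\in A\setminus\{1\}$ centralizes $U_{\pm\alpha}$. Then $w$ commutes with $\tilde a$. Given $\beta$, choose $b\in A$ contracting $U_\beta$, and put $b'=\bar wb\bar w^{-1}\in A$.

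The element $\tilde b'^{-1}w\tilde bw^{-1}$ covers 1 and commutes with $\tilde a$. By (1), it centralizes $\tilde G$. So $w\tilde bw^{-1}$ and $\tilde b'$ induce the same automorphism of $\tilde G$. It follows that both $w\tilde U_\beta w^{-1}$ and $\tilde U_{w\beta}$ lie in $\operatorname{con}(\tilde b')$. They have the same image in $G$, so they coincide by Lemma 5(a). This proves the claim.

Fix $U\in\mathcal U$, with its positive system, and write $\tilde U=\rho_U(U)$. For simple $\alpha$, let $\tilde{\mathcal N}_\alpha$ be the set of elements of $\tilde{\mathcal N}$ inducing $s_\alpha$. By (R) and the claim,
$$\tilde U_{-\alpha}\subset\{1\}\cup\tilde U_\alpha\tilde{\mathcal N}_\alpha\tilde U_\alpha.\tag{2}$$
The sets $\tilde{\mathcal N}_\alpha$ are nonempty and closed under inversion. Together with $\tilde U$ they generate $\tilde G$, because every nondivisible root is Weyl-conjugate to a simple root.

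We show that $Y=\tilde U\tilde{\mathcal N}\tilde U$ equals $\tilde G$. It suffices to prove $wY\subset Y$ for $w\in\tilde{\mathcal N}_\alpha$. Write $\tilde U=\tilde U'\tilde U_\alpha$, where $\tilde U'$ is generated by the other positive root groups and is normalized by $w$. We then need only
$$w\tilde U_\alpha y\subset Y\qquad(y\in\tilde{\mathcal N}).$$
If $y^{-1}\alpha>0$, then $w\tilde U_\alpha y\subset wy\tilde U\subset Y$. Otherwise $(wy)^{-1}\alpha>0$, and (2) and the previous case give
$$w\tilde U_\alpha y=\tilde U_{-\alpha}wy\subset\{wy\}\cup\tilde U_\alpha\tilde{\mathcal N}_\alpha\tilde U_\alpha wy\subset Y .$$

Now write $z\in K$ as $uyu'$, with $u,u'\in\tilde U$ and $y\in\tilde{\mathcal N}$. Then $y$ covers an element of $\mathcal N\cap U=\{1\}$. It normalizes each $\tilde U_\beta$, and these groups embed in $G$, so it centralizes them. Thus $y$ is central. Finally, $uu'\in\tilde U$ covers 1, so $uu'=1$ and $z=y$.

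### Step 3. Removing the central extension

By Lemma 1(b), we can write $g=u_1(g)\cdots u_r(g)$ with Borel maps $u_j:G\to U_j$, for fixed $U_1,\dots,U_r\in\mathcal U$. Put
$$s(g)=\rho_{U_1}(u_1(g))\cdots\rho_{U_r}(u_r(g)),\qquad \omega(g,h)=s(g)s(h)s(gh)^{-1}\in K .$$
Then $s(g)\approx\Phi(g)$ and $\omega(g,h)\approx e$, uniformly in $g$ and $h$.

The abelian group $K$ commutes with $s(a)$ for an ergodic element $a$. By Lemma 5(c), it spans a finite-dimensional abelian $*$-algebra. The minimal projections $f_1,\dots,f_l$ of this algebra commute with $\tilde G$, so they are bundles. Write $\omega=\sum_j\omega_jf_j$. Each $\omega_j$ is a Borel cocycle $G^2\to\mathbb T$.

The map $g\mapsto s(g)f_j$ is a projective representation with multiplier $\omega_j$, covariant for $L^\infty(G/\Gamma)$. Apply Mackey's imprimitivity theorem [Ma] to the associated central extension of $G$. It shows that this representation is induced from an $\omega_j|_\Gamma$-representation of $\Gamma$, of dimension $\operatorname{rank}f_j$. Hence $[\omega_j]\in D(\Gamma)$.

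Let $f$ be the sum of the $f_j$ with $[\omega_j]=0$. By Lemma 2,
$$c\,(e-f)\le\int|\omega(g,h)-e|\,d\nu(g,h).$$
Taking norms gives $f\approx e$.

On each $f_j\le f$, multiply $s$ by a Borel scalar function trivializing $\omega_j$. This gives a Borel, hence continuous, action $\theta$ of $G$ on $f$. Write $g=\prod_j[g_j,h_j]$ with boundedly many factors, by Lemma 1(c). The scalars cancel in commutators, so
$$\theta(g)=f\prod_j[s(g_j),s(h_j)]\approx\prod_j[\Phi(g_j),\Phi(h_j)]\approx\Phi(g).\tag{3}$$

### Step 4. Returning to $\Gamma$

By the imprimitivity theorem again, there are a representation $\rho_0:\Gamma\to U(m)$ and a Borel field of isometries $J(x):\mathbb C^m\to\ell^2$ such that $\theta(g)$ has fibre maps $J(gx)\rho_0(\gamma_{g,x})J(x)^*$. By (3) and Fubini's theorem, we can fix $x$ such that
$$J(gx)\rho_0(\gamma_{g,x})J(x)^*\approx\varphi(\gamma_{g,x})\quad\text{for almost every }g .$$
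The map $g\mapsto(gx,\gamma_{g,x})$ is a bijection $G\to X\times\Gamma$ preserving measure classes. Since $\Gamma$ is countable, there is a single $x'\in X$ with
$$J(x')\rho_0(\gamma)J(x)^*\approx\varphi(\gamma)\quad\text{for all }\gamma\in\Gamma .$$
Multiply on the right by the adjoint of this relation for $\gamma=1$. Since $\varphi(1)\approx e_0$, the representation $\rho(\gamma)=J(x')\rho_0(\gamma)J(x')^*$ satisfies
$$\rho(\gamma)\approx\varphi(\gamma)\quad\text{for all }\gamma\in\Gamma.\tag{4}$$

It remains to compare dimensions. Put $q=\rho(1)\approx e_0$. In the operator-norm case, $m=n$ because $\varepsilon$ is small. In the Hilbert–Schmidt case,
$$|m-n|\le m+n-2\operatorname{Tr}(qe_0)=n\|q-e_0\|_2^2=O(\varepsilon^2)n .$$
If $m<n$, add $n-m$ trivial summands to $\rho$; this preserves (4). So we may assume $m\ge n$.

Write $qe_0=W|qe_0|$, where $W$ is an isometry from $\mathbb C^n$ into the range of $q$. Since $0\le e_0-|qe_0|\le e_0-e_0qe_0\approx0$, we have $W\approx qe_0\approx e_0$. Hence $W^*\rho(\gamma)W\approx\varphi(\gamma)$. This proves (i). It also proves (ii), since in that case $W$ is onto the range of $q$.

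### Step 5. Permutations

Becker and Chapman [BC, Theorem 1.2] proved assertion (iii) for all discrete amenable groups, with a universal constant. We reduce to their theorem. For permutation matrices, the squared $\|\cdot\|_2$-distance is twice the normalized Hamming distance.

Let $\varphi:\Gamma\to\operatorname{Sym}(n)$ have Hamming defect at most $\varepsilon$. By (4), there is a finite-dimensional representation $\rho$ uniformly within $O(\sqrt\varepsilon)$ of $\varphi$ in $\|\cdot\|_2$. Let $L$ be the compact Lie group $\overline{\rho(\Gamma)}$.

For $u\in L$, choose a value $\psi(u)$ of $\varphi$ with $\|\psi(u)-u\|_2=O(\sqrt\varepsilon)$. Then $\psi:L\to\operatorname{Sym}(n)$ has Hamming defect $O(\varepsilon)$, and $\psi\circ\rho$ is uniformly $O(\varepsilon)$-close to $\varphi$.

Every element of the identity component $L^0$ lies in the image of a homomorphism $\mathbb Q\to L$. The group $\mathbb Q$ is amenable and has no nontrivial action on a finite set. By [BC], $\psi$ is therefore uniformly $O(\varepsilon)$-close to the identity on $L^0$.

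Consequently $\psi$ is $O(\varepsilon)$-close to the pullback of a map of defect $O(\varepsilon)$ on the finite group $L/L^0$. Apply [BC] to that map and compose with $\Gamma\to L/L^0$. This proves (iii). ∎

## 6. Proof of Theorem C

Let $G_\infty$ be the product of the real factors. By §3, $H^2(G,\mathbb T)$ has a finite-index torus, namely the image of $\operatorname{Hom}(\pi_1G_\infty,\mathbb R)$. This finite-dimensional vector space has a basis represented by bounded Borel real cocycles, the Kähler cocycles of the Hermitian factors; see [GW, BIW].

If $D(\Gamma)$ is infinite, it contains nontrivial elements of the torus arbitrarily close to the identity. So there is a sequence of real Borel cocycles $\kappa$ with $\|\kappa\|_\infty\to0$ and $0\ne[e^{i\kappa}]\in D(\Gamma)$. Choose finite-dimensional projective representations $\varphi$ with
$$\varphi(\gamma)\varphi(\gamma')=e^{i\kappa(\gamma,\gamma')}\varphi(\gamma\gamma').$$
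Their defects tend to zero in both norms.

Suppose $\Gamma$ is flexibly stable or Ulam stable. Then there are representations $\rho$ and isometries $W$ with $\sup_\gamma\|\varphi(\gamma)-W^*\rho(\gamma)W\|_2=o(1)$.

The formula $\tau(\gamma)T=\varphi(\gamma)T\rho(\gamma)^*$ defines a projective unitary representation on $\operatorname{Hom}(\mathbb C^m,\mathbb C^n)$, with multiplier $e^{i\kappa}$. The unit vector $v=W^*$ satisfies $\sup_\gamma\|\tau(\gamma)v-v\|_2=o(1)$.

Average the projection onto $\mathbb Cv$ over the compact closure of $\operatorname{Ad}\tau(\Gamma)$. The average commutes with $\tau$ and is $o(1)$-close to that projection in operator norm. So its top eigenvalue is simple, with a unit eigenvector $v+o(1)$. On this line, $\tau(\gamma)$ acts by $e^{i\eta(\gamma)}$ with $\|\eta\|_\infty=o(1)$. Far enough along the sequence, taking logarithms gives
$$\kappa(\gamma,\gamma')=\eta(\gamma)+\eta(\gamma')-\eta(\gamma\gamma').$$

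Define the bounded Borel function
$$b(g,x)=\eta(\gamma_{g,x})+\kappa(g,\sigma(x))-\kappa(\sigma(gx),\gamma_{g,x}).$$
The cocycle identity for $\kappa$ gives
$$b(g,hx)+b(h,x)-b(gh,x)=\kappa(g,h).$$
Integrating over $X$ shows that $\kappa$ is a Borel coboundary on $G$. This contradicts $[e^{i\kappa}]\ne0$. ∎
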